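\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\var}{var}
\newcommand{\scp}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sC}{\mathsf{C}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title{Exact semiclassical asymptotics for commutators with a spectral projection}
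\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $P=\one_{(-\infty,0]}(H_\hbar)$, where $H_\hbar$ is a semiclassical Schr\"odinger operator in dimension $d\geq2$. Fournais and Mikkelsen showed that the commutators of $P$ with position and momentum have trace norm $O(\hbar^{1-d})$. We determine the constant in terms of the classical flow. For confining $C^{1,1}$ potentials, with no condition on critical points or periodic orbits, this constant is the lower limit of the rescaled trace norm, and it is the limit when $1/\hbar$ avoids a set of density zero. The exceptional set is empty if the periodic orbits have measure zero, but it cannot be removed in general. We also treat other Schatten norms. The Hilbert--Schmidt case proves a conjecture of Deleporte and Lambert on fluctuations of free fermions.
\end{abstract}

\section{Introduction and main result}

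Let $H_\hbar=-\hbar^2\Delta+V$ act in $L^2(\R^d)$, $d\geq2$, and put $P=\one_{(-\infty,0]}(H_\hbar)$ and $Q_j=-i\hbar\partial_{x_j}$. For potentials that are smooth near the classically allowed region, Fournais and Mikkelsen \cite{FM} proved that the trace norms
\[
 \norm{[P,x_j]}_1,\qquad \norm{[P,Q_j]}_1\qquad\text{and}\qquad \norm{[P,e^{i\scp{t}{x}}]}_1
\]
are $O(\hbar^{1-d})$. Our subject is the leading term of these norms. More generally, we study $\norm{[P,A]}_q^q=\Tr|[P,A]|^q$ for an operator and a symbol of the form
\begin{equation}\label{eq:A}
 A=u_0(x)+\sum_{j=1}^du_j(x)Q_j,\qquad a(x,\xi)=u_0(x)+\sum_{j=1}^du_j(x)\xi_j.
\end{equation}
Here the $u_j$ are smooth complex valued functions, and $u_j$, $\nabla u_j$ grow at most polynomially. The potential will satisfy the following conditions.

\begin{assumption}\label{ass}
The function $V\in L^1_{loc}(\R^d)$ is real valued, and there are $\varepsilon>0$ and bounded open sets with $\overline{\Omega}_\varepsilon\subset\Omega_V$ such that
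\begin{enumerate}[$1)$]
\item $V\in C^1(\Omega_V)$ and $\nabla V$ is locally Lipschitz in $\Omega_V$,
\item $V\geq\varepsilon$ outside $\Omega_\varepsilon$.
\end{enumerate}
\end{assumption}

In \cite{FM} the potential is in addition smooth in $\Omega_V$. The first condition gives a well defined classical flow, and the second makes the spectrum below $\varepsilon$ discrete. Zero may be a critical value of $V$, and $\{V=0\}$ may have positive measure.

Let $p(x,\xi)=|\xi|^2+V(x)$, and let $\Phi_t$ be the flow of $\dot x=2\xi$, $\dot\xi=-\nabla V(x)$ on the bounded open set $U=\{p<\varepsilon\}$. The Liouville measure $\mu$ on $\Sigma=\{p=0\}$ is given by
\[
 \int_\Sigma c\,d\mu=\frac12\int_{\{V<0\}}\int_{S^{d-1}}c\big(x,|V(x)|^{\frac12}\omega\big)\,|V(x)|^{\frac d2-1}\,d\omega\,dx .
\]
For $z\in\Sigma$ and $T>0$ let $K_{z,T}$ be the operator in $L^2(0,T)$ with integral kernel
\[
 K_{z,T}(t,t')=\frac1{2\pi}\,\frac{a(\Phi_tz)-a(\Phi_{t'}z)}{t-t'}.
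\]
The quantum and classical quantities to be compared are
\begin{equation}\label{eq:Gamma}
 \gamma_q(\hbar)=(2\pi\hbar)^{d-1}\norm{[P,A]}_q^q
 \qquad\text{and}\qquad
 \Gamma_q(a)=\lim_{T\to\infty}\frac1T\int_\Sigma\norm{K_{z,T}}_q^q\,d\mu(z).
\end{equation}

\begin{thm}\label{thm:main}
Let $d\geq2$, let $V$ satisfy Assumption~\ref{ass} and let $A$ be as in \eqref{eq:A}. Let $q>\frac12$; if $V$ is smooth in $\Omega_V$, any $q>0$ is allowed. Then $\gamma_q$ is bounded on every interval $(0,\hbar_0]$. The limit $\Gamma_q(a)$ exists and is finite, and it is positive unless $\{p,a\}=0$ $\mu$-almost everywhere. Moreover:
\begin{enumerate}[i)]
\item There is a set $\mathcal E\subset(0,\infty)$ with $|\mathcal E\cap[\Lambda,\Lambda+1]|\to0$ as $\Lambda\to\infty$, such that
\[
 \norm{[P,A]}_q^q=(2\pi\hbar)^{1-d}\big(\Gamma_q(a)+o(1)\big)\qquad\text{as }\hbar\to0,\ \hbar^{-1}\notin\mathcal E .
\]
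\item If $q\leq2$, then $\liminf_{\hbar\to0}\gamma_q(\hbar)=\Gamma_q(a)$, with no values of $\hbar$ excluded.
\item If the periodic points of the flow form a $\mu$-null set, then $\lim_{\hbar\to0}\gamma_q(\hbar)=\Gamma_q(a)$.
\end{enumerate}
\end{thm}

The case $q=1$ contains the main theorem of \cite{FM} and replaces its bound by an asymptotic formula. The case $q=2$ concerns the determinantal point process with kernel $P$. For a real function $u$, the sum $\mathrm X(u)$ of the values of $u$ at the points of this process has variance $\frac12\norm{[P,u]}_2^2$.

\begin{corollary}\label{cor}
Let $d\geq2$, let $V$ satisfy Assumption~\ref{ass} and let $u\in C_0^\infty(\R^d)$ be real. Regarding $u$ as a function on phase space, we have
\[
 \liminf_{\hbar\to0}\,(2\pi\hbar)^{d-1}\var\mathrm X(u)=\frac1{8\pi^2}\int_\Sigma\int_\R\frac{|u(\Phi_tz)-u(z)|^2}{t^2}\,dt\,d\mu(z),
\]
and the lower limit is a limit in the situations i) and iii) of the theorem. If $u$ is not locally constant on $\{V<0\}$, there are $c,C>0$ such that $c\hbar^{1-d}\leq\var\mathrm X(u)\leq C\hbar^{1-d}$ for all small $\hbar$.
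\end{corollary}

One might hope that $\gamma_q(\hbar)$ always converges. This is false, already for the trace norms and potentials of \cite{FM}. The range of $q$ in ii) is optimal as well.

\begin{prop}\label{prop:example}
For every $d\geq2$ there is a potential, satisfying Assumption~\ref{ass} and smooth in $\Omega_V$, with the following properties. If $A=x_1$ and $q\geq1$, or if $A=Q_1$ and $q<2$, then $\limsup_{\hbar\to0}\gamma_q(\hbar)>\Gamma_q(a)$. If $A=Q_1$ and $q>2$, then $\liminf_{\hbar\to0}\gamma_q(\hbar)<\Gamma_q(a)$.
\end{prop}

\begin{remark}
Since $\norm{K_{z,T}}_1\geq\int_0^T|K_{z,T}(t,t)|\,dt$, we have $\Gamma_1(a)\geq\frac1{2\pi}\int_\Sigma|\{p,a\}|\,d\mu$. The right hand side is the constant suggested by a formal use of the symbolic calculus, and in general it is too small. For $d=2$ and $V=|x|^2-1$, ladder operators give $\norm{[P,x_1]}_1\sim(3\hbar)^{-1}$. Thus $\Gamma_1(x_1)=2\pi/3$, while the formal value is $4/3$.
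\end{remark}

Theorem~\ref{thm:main} and Corollary~\ref{cor} are proved in Section~\ref{sec:proof}, and Proposition~\ref{prop:example} in the appendix. The proof of the theorem has three parts. In the first we count eigenvalues in intervals of length $\hbar$ and deduce that the singular values of $[P,A]$ decay on the scale $\hbar^{1-d}$. This reduces the problem to even moments.

In the second part we compute these moments. The kernel of $K_{z,T}$ is symmetric, and we show that for this reason the moments do not change, to leading order, when the Fermi level moves by a multiple of $\hbar$. Averaging over the Fermi level then removes the influence of periodic orbits. The argument applies unless a cluster of eigenvalues sits at the Fermi level itself.

The third part deals with such clusters. They occur only for few values of $\hbar$, and a determinant inequality shows that they cannot lower the norm when $q\leq2$.

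Trace norm bounds on these commutators are the hypothesis on the initial state in the derivation of Hartree--Fock dynamics by Benedikter, Porta and Schlein \cite{BPS}. After \cite{FM}, upper bounds were obtained with magnetic fields \cite{BBMN} and at low temperature \cite{CLLS}. C\'ardenas and Lafleche \cite{CL} treated Hartree minimisers and non-smooth potentials for $d=3$. They need $V\in C^{1,1}$ for the optimal bound on $[P,Q_j]$, but only $V\in C^{1,1/2}$ for $[P,x_j]$. Bounds for all $q>0$ on commutators with characteristic functions are given in \cite{MZ}. To our knowledge, the leading term of the trace norms above was known only in explicit models such as the harmonic oscillator, see \cite{Laf}.

The two-sided bound in Corollary~\ref{cor} was conjectured by Deleporte and Lambert \cite[Conjecture 1]{DL1}, who proved a lower bound of order $\hbar^{2-d}$; we have made explicit the non-degeneracy condition on $u$. In \cite{DL2} they computed the limiting variance for $d=1$, pointed out the difficulty with symmetric double wells, and stated the asymptotics for $d\geq2$ as an open problem. The closest earlier formulas in higher dimensions that we know of are the second order Szeg\H{o} asymptotics on closed manifolds, which also involve the flow. See \cite{GO1} for Zoll manifolds and \cite{GO2,LRS} beyond that case.

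Several of our tools are borrowed. Double commutators are used for the upper bound in \cite{FM}, and wave packets are a standard device for $C^{1,1}$ coefficients \cite{Smith}. Operators along the orbits of a flow are studied in \cite{CMX}. The relation between clusters and periodic orbits goes back to \cite{DG}.

\section{Preliminaries}

\subsection{Assumptions and notation}

Assumption~\ref{ass} is in force throughout, and $H_\hbar$ is defined by its quadratic form. The symbol $o(1)$ refers to $\hbar\to0$ with all other parameters fixed. For operators it is meant in the operator norm $\norm\cdot$. We write $\Pi^\perp=1-\Pi$ for a projection $\Pi$. We set $\kappa=2$, except that for smooth $V$ we let $\kappa\geq2$ be an integer as large as needed. In either case we may assume $\kappa q>1$.

The measure $\mu$ is finite and gives no mass to $\{\xi=0\}$. Away from the critical points of $p$ it equals $|\nabla p|^{-1}$ times surface measure. It is invariant under $\Phi_t$, because $p$ and Lebesgue measure are.

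Let $\Theta=\one_{(-\infty,\varepsilon/2]}(H_\hbar)$. The Lieb--Thirring inequality for $V-\varepsilon$ shows that $\Theta$ has rank $O(\hbar^{-d})$. Let $\psi_k$ be an orthonormal basis of eigenfunctions in its range, with eigenvalues $E_1\leq E_2\leq\dots$, and put
\[
 D=\hbar^{-1}H_\hbar,\qquad e_k=\hbar^{-1}E_k,\qquad N(s,L)=\#\{k:|e_k-s|\leq L\},\qquad P_s=\one_{(-\infty,s]}(D).
\]
For bounded Lipschitz $\phi$, Agmon's identity reads
\[
 \norm{Q(e^{\phi/\hbar}\psi_k)}^2+\int(V-E_k-|\nabla\phi|^2)\,e^{2\phi/\hbar}|\psi_k|^2\,dx=0 .
\]
Taking $\phi=\frac12\sqrt\varepsilon\min\{\dist(x,\Omega_\varepsilon),n\}$ and letting $n\to\infty$, we get
\begin{equation}\label{eq:agmon}
 \norm{e^{\sqrt\varepsilon\dist(x,\Omega_\varepsilon)/(2\hbar)}Q^\alpha\psi_k}\leq C,\qquad|\alpha|\leq1 .
\end{equation}
Hence $[P,A]=(A^*P)^*-AP$ has bounded rank and norm for $\hbar$ in a compact subset of $(0,\infty)$, and only small $\hbar$ need be considered. If the $u_j$ are multiplied by a cutoff equal to one near $\overline\Omega_\varepsilon$, the $O(\hbar^{-d})$ non-zero singular values of $[P,A]$ change by $O(\hbar^\infty)$. So from now on we assume $u_j\in C_0^\infty(\Omega_V)$. Interior elliptic regularity gives $\psi_k\in H^{\kappa+1}_{loc}(\Omega_V)$ and
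\begin{equation}\label{eq:elliptic}
 \norm{\chi Q^\beta\Theta}\leq C_\chi,\qquad\chi\in C_0^\infty(\Omega_V),\ |\beta|\leq\kappa .
\end{equation}

Fix an open set $\Omega$ with $\overline\Omega_\varepsilon\subset\Omega$ and $\overline\Omega\subset\Omega_V$, and a real $\varphi\in C_0^\infty(B(0,1))$ with $\norm\varphi=1$. For $z=(x,\xi)$, $v\in L^2(\R^d)$ and a bounded function $c$ on $\R^{2d}$ define
\[
 v_z(y)=\hbar^{-\frac d4}e^{i\xi\cdot(y-x)/\hbar}\,v\Big(\frac{y-x}{\sqrt\hbar}\Big),\qquad
 \Op(c)=\frac1{(2\pi\hbar)^d}\int c(z)\,|\varphi_z\rangle\langle\varphi_z|\,dz .
\]
Then $\Op(1)=1$, $\Op(c)^*=\Op(\bar c)$ and $\norm{\Op(c)}\leq\norm c_\infty$. The probability measures $m_k=(2\pi\hbar)^{-d}|\scp{\varphi_z}{\psi_k}|^2dz$ satisfy $m_k(c):=\int c\,dm_k=\scp{\psi_k}{\Op(c)\psi_k}$.

The Weyl symbol of $\Op(c)$ is the convolution of $c$ with the Wigner function of $\varphi$, rescaled to width $\sqrt\hbar$. For $c\in C_0^\infty$ it tends to $c$ in the Schwartz space. The Weyl calculus \cite[Chapter 4]{Zw} therefore gives
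\begin{equation}\label{eq:calculus}
\begin{gathered}
 \Op(c_1)\Op(c_2)=\Op(c_1c_2)+o(1),\qquad uQ^\beta\Op(c_1)=\Op(u\xi^\beta c_1)+o(1),\\
 i\hbar^{-1}[\Op(c_1),\Op(c_2)]=\Op(\{c_1,c_2\})+o(1),
\end{gathered}
\end{equation}
uniformly for $c_1,c_2$ in bounded subsets of $C_0^\infty$. Here $u=u(x)$ is bounded with all its derivatives, and $\{c_1,c_2\}=\nabla_\xi c_1\cdot\nabla_xc_2-\nabla_xc_1\cdot\nabla_\xi c_2$. The first relation extends to the closure $\mathcal C$ of $C_0^\infty(U)$ in the supremum norm.

\begin{lemma}\label{lem:egorov}
If $c\in C_0^\infty(U)$, then $i[D,\Op(c)]=\Op(\{p,c\})+o(1)$. If $c\in\mathcal C$ and $t\in\R$, then
\[
 e^{itD}\Op(c)e^{-itD}=\Op(c\circ\Phi_t)+o(1).
\]
In particular $m_k(c\circ\Phi_t)=m_k(c)+o(1)$, uniformly in $k$.
\end{lemma}

\begin{proof}
Let $c\in C_0^\infty(U)$. The kernel of $\Op(c)$ is smooth and supported where $x,y\in\Omega$ and $|x-y|\leq2\sqrt\hbar$. It is bounded by $C_n\hbar^{-d}(1+|x-y|/\hbar)^{-n}$ for all $n$. Since $V(x)-V(y)=\nabla V(x)\cdot(x-y)+O(|x-y|^2)$, Schur's test gives
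\[
 i\hbar^{-1}[V,\Op(c)]=-\sum_j(\partial_jV)\Op(\partial_{\xi_j}c)+O(\hbar).
\]
Also $i\hbar^{-1}[Q_j^2,\Op(c)]=Q_j\Op(\partial_{x_j}c)+\Op(\partial_{x_j}c)Q_j$. We approximate $\partial_jV$ uniformly on $\Omega$ by smooth functions and use \eqref{eq:calculus}. This proves the first claim, uniformly on bounded subsets of $C_0^\infty(U)$.

It is enough to prove the second claim for $c\in C_0^\infty(U)$. Choose smooth $V_n$ that converge to $V$ in $C^1(\overline\Omega)$ and are bounded in $C^2(\overline\Omega)$, and let $\Phi^n_t$ be the corresponding flows. For large $n$, conservation of energy shows that $c_\tau=c\circ\Phi^n_\tau$ belongs to $C_0^\infty(U)$. Its gradient is bounded uniformly in $n$ and $|\tau|\leq|t|$. By the first claim,
\[
 \Big\|\frac d{d\tau}e^{i\tau D}\Op(c_{t-\tau})e^{-i\tau D}\Big\|\leq\norm{\{V-V_n,c_{t-\tau}\}}_\infty+o(1).
\]
Integrate from $0$ to $t$, let $\hbar\to0$, and then let $n\to\infty$.
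\end{proof}

\subsection{Weyl-asymptotics in short intervals}

For $z=(x,\xi)\in\Omega\times\R^d$ and $M\geq1$ put
\[
 r(z)=|\xi|+|\nabla V(x)|+\sqrt\hbar,\qquad S_M(E)=\{z\in\Omega\times\R^d:|p(z)-E|\leq M\sqrt\hbar\,r(z)\}.
\]
If $E\leq2\varepsilon/3$ and $\hbar$ is small, depending on $M$, then $S_M(E)\subset U\cap\{|p-E|\leq CM\sqrt\hbar\}$.

\begin{lemma}\label{lem:packets}
Let $E=s\hbar\leq2\varepsilon/3$ and let $\hbar$ be small, depending on $M$. With $C$ independent of $s$ and $M$:
\begin{enumerate}[a)]
\item $m_k(\R^{2d}\setminus S_M(E))\leq CM^{-2}$ whenever $|e_k-s|\leq1$.
\item $\sum_{|e_k-s|\leq1}|\scp{\varphi_z}{\psi_k}|^2\leq C\sqrt\hbar/r(z)$ for all $z\in U$.
\item $\int\one_{S_M(E)}(x,\xi)\,r(x,\xi)^{-1}d\xi\leq CM\sqrt\hbar$ for all $x\in\Omega$.
\end{enumerate}
Consequently, for all $s\in\R$, all $L\geq1$ and small $\hbar$,
\begin{equation}\label{eq:window}
 N(s,L)\leq CL\hbar^{1-d},\qquad\sum_k\frac1{L^2+(e_k-s)^2}\leq\frac{C\hbar^{1-d}}L .
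\end{equation}
\end{lemma}

\begin{proof}
For $x\in\Omega$ a direct calculation gives
\begin{equation}\label{eq:packet}
 (H_\hbar-p(z))\varphi_z=\sqrt\hbar\,\big(\nabla V(x)\cdot y\,\varphi-2i\xi\cdot\nabla\varphi\big)_z+\hbar\,(R_x)_z,
\end{equation}
where $R_x(y)=-\Delta\varphi(y)+\hbar^{-1}\big(V(x+\sqrt\hbar y)-V(x)-\sqrt\hbar\nabla V(x)\cdot y\big)\varphi(y)$. The functions $R_x$ are supported in $B(0,1)$ and uniformly bounded in $W^{2,\infty}$.

a) Pairing \eqref{eq:packet} with $\psi_k$ yields
\[
 \frac{|p(z)-E|}{\sqrt\hbar\,r(z)}\,|\scp{\varphi_z}{\psi_k}|\leq2\sum_v|\scp{v_z}{\psi_k}|,
\]
where $v$ runs through $\varphi$, $y_j\varphi$, $\partial_j\varphi$ and $R_x$. By Plancherel's theorem in $\xi$, each term on the right is bounded in $L^2(\Omega\times\R^d,(2\pi\hbar)^{-d}dz)$. Now use Chebyshev's inequality. The region $x\notin\Omega$ has mass $O(\hbar^\infty)$ by \eqref{eq:agmon}.

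b) The sum is the supremum of $|\scp{\varphi_z}\psi|^2$ over unit vectors $\psi$ in the span of these $\psi_k$. Such vectors satisfy $\norm{(D-s)\psi}\leq1$. We may assume $r(z)\geq2\sqrt\hbar$. The trajectory $z(t)=\Phi_tz$ then satisfies $|\dot z(0)|\geq r(z)/3$ and $|\ddot z|\leq C|\dot z|$. Hence there is $t_0>0$, independent of $z$, with $|z(t)-z(t')|\geq r(z)|t-t'|/6$ on $[0,t_0]$.

If $v,v'$ are supported in $B(0,1)$ and bounded in $W^{2,\infty}$, two integrations by parts give $|\scp{v_{z_1}}{v'_{z_2}}|\leq C(1+|z_1-z_2|^2/\hbar)^{-1}$. Schur's test for the Gram kernel therefore shows that for all $f\in L^2(\R^d)$
\begin{equation}\label{eq:bessel}
 \int_0^{t_0}\Big(|\scp{\varphi_{z(t)}}f|^2+|\scp{(R_{x(t)})_{z(t)}}f|^2\Big)dt\leq\frac{C\sqrt\hbar}{r(z)}\norm f^2 .
\end{equation}
By \eqref{eq:packet} and the equations of motion,
\[
 i\partial_t\varphi_{z(t)}=(D-s)\varphi_{z(t)}-(R_{x(t)})_{z(t)}+\hbar^{-1}\big(E-p(z)+2|\xi(t)|^2\big)\varphi_{z(t)} .
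\]
The last term has a real coefficient, so it does not contribute to the derivative of $F(t)=|\scp{\varphi_{z(t)}}\psi|^2$. Thus \eqref{eq:bessel}, with $f=\psi$ and $f=(D-s)\psi$, gives $\int_0^{t_0}(F+|F'|)\,dt\leq C\sqrt\hbar/r(z)$. This bounds $F(0)$.

c) Fix $x$ and let $r_0=|\nabla V(x)|+\sqrt\hbar$. Let $\rho_1\leq\rho_2\leq C$ be the extreme values of $|\xi|$ for $(x,\xi)\in S_M(E)$. Then $\rho_2^2-\rho_1^2\leq2M\sqrt\hbar(\rho_2+r_0)$. Since $d\geq2$, the integral is at most
\[
 C\int_{\rho_1}^{\rho_2}\frac{\rho\,d\rho}{\rho+r_0}\leq C\,\frac{\rho_2(\rho_2-\rho_1)}{\rho_2+r_0}\leq CM\sqrt\hbar .
\]

Finally, fix $M$ so that the bound in a) is at most $\frac12$. Then b) and c) give $\frac12N(s,1)\leq\sum_{|e_k-s|\leq1}m_k(S_M(E))\leq C\hbar^{1-d}$. For $s\hbar>2\varepsilon/3$ we have $N(s,1)=0$. Summing over unit intervals proves \eqref{eq:window}.
\end{proof}

Fix an even function $0\leq w\in C_0^\infty(-1,1)$ with integral one. For $L>0$ let
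\[
 w_L(e)=L^{-1}w(e/L),\qquad g_L(e)=\int_e^\infty w_L(e')\,de' .
\]

\begin{prop}\label{prop:weyl}
If $c\in\mathcal C$ vanishes at the critical points of $p$, then
\[
 \lim_{L\to\infty}\limsup_{\hbar\to0}\Big|(2\pi\hbar)^{d-1}\sum_kw_L(e_k)m_k(c)-\frac1{2\pi}\int_\Sigma c\,d\mu\Big|=0 .
\]
\end{prop}

\begin{proof}
By \eqref{eq:window} both terms are bounded by $C\norm c_\infty$, so we may approximate $c$ uniformly. If $c$ has compact support in $U'=U\cap\{\nabla p\neq0\}$, then $c=\sum_j(c\{p,z_j\}|\nabla p|^{-2})\{p,z_j\}$, where the $z_j$ are the coordinates of $\R^{2d}$. It is therefore enough to treat $c=c_2\{p,c_1\}$ with $c_1,c_2\in C_0^\infty(U')$. We put $B_j=\Op(c_j)$ and compute $I=\Tr(g_L(D)\,i[B_1,B_2])$ in two ways.

By \eqref{eq:packet}, $\scp{\varphi_z}{g_L(D)\varphi_z}\to\one_{\{p<0\}}(z)$ for $z\in U$ outside the null set $\Sigma$. Since $g_L(D)$ has rank $O(\hbar^{-d})$, \eqref{eq:calculus} and the divergence theorem give
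\begin{equation}\label{eq:stokes}
 (2\pi\hbar)^{d-1}I\longrightarrow\frac1{2\pi}\int_{\{p<0\}}\{c_1,c_2\}\,dz=-\frac1{2\pi}\int_\Sigma c\,d\mu .
\end{equation}

On the other hand, $[D,B_j]$ is bounded, so $\norm{\Theta^\perp B_j\psi_k}+\norm{\Theta^\perp B_j^*\psi_k}\leq C\hbar$ when $E_k\leq\varepsilon/4$. In terms of matrix elements in the basis $\psi_k$ we get
\[
 I=i\sum_{k,l}\big(g_L(e_k)-g_L(e_l)\big)(B_1)_{kl}(B_2)_{lk}+O(\hbar^{2-d}).
\]
We have
\[
 |g_L(e)-g_L(e')+w_L(e)(e-e')|\leq C\,\frac{(e-e')^2}{L^2+e^2}.
\]
For $|e|\leq2L$ this is Taylor's formula. For $|e|>2L$ the left hand side is at most one, and it vanishes unless $|e-e'|\geq|e|/2$. Moreover $\sum_l(e_k-e_l)^2|(B_1)_{kl}(B_2)_{lk}|\leq\norm{[D,B_1]}\norm{[D,B_2]}$. Hence \eqref{eq:window} gives
\[
 I=-\sum_kw_L(e_k)\scp{\psi_k}{i[D,B_1]\Theta B_2\psi_k}+O(L^{-1}\hbar^{1-d})+O(\hbar^{2-d}).
\]
By Lemma~\ref{lem:egorov} the inner products equal $m_k(c)+o(1)$. Comparison with \eqref{eq:stokes} finishes the proof.
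\end{proof}

\subsection{Singular value estimates}

The classical operators are commutators too. In $L^2(\R)$ let $\sD=-i\partial_t$, $\sP=\one_{(-\infty,0]}(\sD)$ and $\one_T=\one_{(0,T)}(t)$. For a function $c$ on $U$ put $c^z(t)=c(\Phi_tz)$. Off the diagonal $\sP$ has the kernel $(2\pi i(t-t'))^{-1}$, so
\begin{equation}\label{eq:K}
 iK_{z,T}=\one_T[\sP,a^z]\one_T .
\end{equation}
We will use the standard solution of the Sylvester equation. If $X$ maps the spectral subspace $\{D\leq s\}$ to the subspace $\{D\geq s+L\}$, $L>0$, and $\ad_DX=[D,X]$, then
\begin{equation}\label{eq:sylvester}
 X=\int_0^\infty\frac{t^{n-1}}{(n-1)!}\,e^{-tD}(\ad_D^nX)e^{tD}\,dt,\qquad\text{and so}\qquad\norm X\leq L^{-n}\norm{\ad_D^nX}.
\end{equation}
This follows by integrating by parts $n$ times, and it holds equally for $\sD$.

\begin{lemma}\label{lem:sv}
For small $\hbar$, all $z\in\Sigma$ and all $T\geq1$, the singular values satisfy
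\[
 \sigma_n([P,A])\leq C(1+n\hbar^{d-1})^{-\kappa},\qquad\sigma_n(K_{z,T})\leq C(1+n/T)^{-\kappa}.
\]
In particular $\gamma_q(\hbar)$ and $T^{-1}\norm{K_{z,T}}_q^q$ are bounded whenever $\kappa q>1$.
\end{lemma}

\begin{proof}
Since $[P,A]=(P^\perp A^*P)^*-P^\perp AP$, it is enough to consider $P^\perp AP$; the argument for $A^*$ is identical. We have $[D,A]=A_2+i\sum_ju_j\partial_jV$, where $A_2$ is a polynomial of degree two in $Q$ with coefficients bounded in $C_0^\infty(\Omega_V)$. For Lipschitz $v$ we have $\hbar^{-1}[Q_j^2,v]=-i(Q_j(\partial_jv)+(\partial_jv)Q_j)$. It follows that $Y=\ad_D^\kappa A$ is a sum of terms $Q^\alpha vQ^\beta$ with $|\alpha|\leq1$, $|\beta|\leq\kappa$, and $v$ bounded and compactly supported in $\Omega_V$. By \eqref{eq:elliptic},
\[
 \norm{AP}+\norm{[D,A]P}+\norm{(1+|H_\hbar|)^{-\frac12}YP}\leq C,
\]
and $(D-e_k)^\kappa A\psi_k=Y\psi_k$ holds in the dual of the form domain.

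Let $L\geq1$. We have $P_{-L}=0$ unless $\hbar L\leq C$, and $\norm{e^{-tD}P^\perp(1+|H_\hbar|)^{1/2}}\leq1+(\hbar/t)^{1/2}$. So the integral formula in \eqref{eq:sylvester} gives
\[
 \norm{P^\perp AP_{-L}}\leq C\int_0^\infty t^{\kappa-1}\big(1+(\hbar/t)^{\frac12}\big)e^{-tL}\,dt\leq CL^{-\kappa}
\]
when $P_{-L}\neq0$. The rank of $P^\perp A(P-P_{-L})$ is at most $CL\hbar^{1-d}$ by \eqref{eq:window}. This proves the first bound.

The derivatives of $a^z$ up to order $\kappa$ are bounded uniformly in $z$. Hence \eqref{eq:sylvester} gives $\norm{\sP^\perp a^z\one_{(-\infty,-L]}(\sD)}\leq CL^{-\kappa}$. After a Fourier transform, $\one_{(-L,0]}(\sD)\one_T$ has the kernel $(2\pi)^{-1/2}e^{-iet}$ on $(-L,0)\times(0,T)$. Keep the first $n=\lceil10LT\rceil$ terms of the exponential series. This gives an operator of rank at most $n$, with an error of norm at most $(LT)^{n+1/2}/n!\leq CL^{-\kappa}$. The second bound now follows from \eqref{eq:K}.
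\end{proof}

\section{Distribution of the singular values}

\subsection{Auxiliary bounds}

We first replace $A$ by a bounded operator. Fix $\theta\in C_0^\infty(U)$ with $0\leq\theta\leq1$ and $\theta=1$ on $\{p\leq3\varepsilon/4\}$. Let $b=\theta a$ and $B=\Op(b)$.

\begin{lemma}\label{lem:HS}
Let $g:\R\to[0,1]$ be a Borel function equal to $1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$. If $\hbar(|s|+1)\leq\varepsilon/4$, then $X=[g(D-s),B]$ satisfies
\[
 \norm{X\psi_k}\leq\frac C{1+|e_k-s|},\qquad\norm{X\Theta^\perp}_2^2\leq C\hbar^{2-d},\qquad\norm X_2^2\leq C\hbar^{1-d},
\]
with $C$ independent of $g$ and $s$. Moreover $\norm{[P,A-B]}_2^2=o(\hbar^{1-d})$.
\end{lemma}

\begin{proof}
The first bound holds because $X\psi_k=(g(D-s)-g(e_k-s))B\psi_k$ and $\norm{(D-e_k)B\psi_k}\leq C$. The second holds because $X\Theta^\perp=g(D-s)B\Theta^\perp$ and $\norm{\Theta^\perp B^*\psi_k}\leq C\hbar$ for $E_k\leq\varepsilon/4$. The third follows from these and \eqref{eq:window}.

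Let $f_k=\Op(1-\theta)\psi_k$. By Lemma~\ref{lem:packets} a), $\norm{f_k}^2\leq m_k(1-\theta)=o(1)$ uniformly in $k$. By \eqref{eq:elliptic} and \eqref{eq:calculus}, $\norm{Af_k}^2\leq\norm{f_k}\norm{A^*Af_k}=o(1)$. Since $A\Op(\theta)=B+o(1)$, we get $\norm{(A-B)\psi_k}=o(1)$. For $e_k<0$ we also have $\norm{P^\perp(A-B)\psi_k}\leq|e_k|^{-1}\norm{[D,A-B]\psi_k}\leq C|e_k|^{-1}$. So for any fixed $L$ and small $\hbar$,
\[
 \norm{P^\perp(A-B)P}_2^2\leq\sum_k\frac C{L^2+e_k^2}\leq\frac{C\hbar^{1-d}}L .
\]
The same argument applies to $A^*-B^*$.
\end{proof}

Next we smooth the projection. For fixed $\delta\in(0,1]$ let
\[
 C_s=[g_\delta(D-s),B]\quad(s\in\R),\qquad\sC_z=[g_\delta(\sD),b^z]\quad(z\in U).
\]
With $\hat w(t)=\int w(e)e^{-ite}de$, we have $g_\delta(e)=\frac12+\frac i{2\pi}\,\mathrm{p.v.}\!\int\hat w(\delta t)e^{ite}\,\frac{dt}t$. Therefore $\sC_z$ has the kernel
\begin{equation}\label{eq:symmetric}
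 \sC_z(t,t')=\frac i{2\pi}\,\hat w(\delta(t-t'))\,\frac{b^z(t)-b^z(t')}{t-t'}=\sC_z(t',t).
\end{equation}

\begin{lemma}\label{lem:words}
Let $W_s$ be a product of factors $B$, $C_s$, $C_s^*$, not all equal to $B$. Let $\mathsf W_z$ be the corresponding product of $b^z$, $\sC_z$, $\sC_z^*$. Then $\mathsf W_z$ has a kernel of the form $F_{t'-t}(\Phi_tz)$, where $t\mapsto F_t\in\mathcal C$ is continuous and rapidly decreasing, and each $F_t$ vanishes at the critical points of $p$. Uniformly in $k$ and $s$,
\[
 \scp{\psi_k}{W_s\psi_k}=\int_\R m_k(F_t)\,e^{it(e_k-s)}\,dt+o(1).
\]
\end{lemma}

\begin{proof}
We show that there is an $F$ with the stated properties such that
\begin{equation}\label{eq:rep}
 W_s=\int\Op(F_\tau)e^{i\tau(D-s)}d\tau+o(1),\qquad\mathsf W_z=\int(F_\tau)^ze^{i\tau\sD}d\tau,
\end{equation}
uniformly in $s$. The formula for $g_\delta$ gives
\[
 C_s=\frac i{2\pi}\int\hat w(\delta\tau)\,\frac{e^{i\tau D}Be^{-i\tau D}-B}\tau\,e^{i\tau(D-s)}d\tau .
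\]
The quotient is bounded by $\norm{[D,B]}$. By Lemma~\ref{lem:egorov} and dominated convergence, \eqref{eq:rep} holds for $C_s$ and $\sC_z$ with $F_\tau=\frac i{2\pi}\hat w(\delta\tau)\int_0^1\{p,b\}\circ\Phi_{t\tau}\,dt$.

By \eqref{eq:calculus}, Lemma~\ref{lem:egorov} and dominated convergence, the representation \eqref{eq:rep} is preserved by the remaining operations. The adjoint corresponds to $\overline{F_{-\tau}}\circ\Phi_\tau$, and a product to $\int F_t\,(F'_{\tau-t}\circ\Phi_t)\,dt$. Multiplication by $B$ on the left or right corresponds to $bF_\tau$ or $F_\tau\,(b\circ\Phi_\tau)$.
\end{proof}

\subsection{The case without a cluster at the Fermi level}

The estimates of this subsection hold for every potential satisfying Assumption~\ref{ass}. They yield asymptotics when few eigenvalues lie very close to the Fermi level.

\begin{prop}\label{prop:moments}
For every integer $n\geq1$ the limit $\Gamma_{2n}(a)$ exists. There is a constant $C_n$ such that for all fixed $s_0\in\R$ and $\delta\in(0,1]$,
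\[
 \Big|(2\pi\hbar)^{d-1}\Tr|[P_{s_0},B]|^{2n}-\Gamma_{2n}(a)\Big|\leq C_n\big(\delta+\hbar^{d-1}N(s_0,\delta)\big)+o(1).
\]
\end{prop}

\begin{proof}
Let $\mathcal M(s)=(2\pi\hbar)^{d-1}\Tr(C_s^*C_s)^n$. Let $F$ be associated with $(C_s^*C_s)^n$ by Lemma~\ref{lem:words}, and put $J_\delta=\int_\Sigma F_0\,d\mu$.

\emph{Step 1: moving the Fermi level.} We claim that, locally uniformly in $s$,
\begin{equation}\label{eq:shift}
 |\mathcal M(s)-\mathcal M(s_0)|\leq C_n\hbar^{d-1}\big(N(s_0,\delta)+N(s,\delta)\big)+o(1).
\end{equation}
Let $Y_s=(C_s^*C_s)^{n-1}C_s^*$ and $y_k(e)=\scp{\psi_k}{[B,Y_{e_k-e}]\psi_k}$. Note that $|y_k|\leq(2\norm b_\infty)^{2n}$, a bound independent of $\delta$. Since $\partial_sC_s=[w_\delta(D-s),B]$, cyclicity of the trace gives
\begin{equation}\label{eq:derivative}
 \frac d{ds}\Tr(C_s^*C_s)^n=2n\operatorname{Re}\sum_kw_\delta(e_k-s)\,y_k(e_k-s).
\end{equation}
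By \eqref{eq:symmetric}, both $\sC_z$ and $\sC_z^*$ have symmetric kernels. The product $(\sC_z^*\sC_z)^{n-1}\sC_z^*$ reads the same in both directions, so its kernel is symmetric too. Its commutator with $b^z$ thus has an antisymmetric kernel. For the function $G$ associated with $[B,Y_s]$ by Lemma~\ref{lem:words}, this says $G_t=-G_{-t}\circ\Phi_t$. Lemma~\ref{lem:egorov} now gives
\[
 y_k(e)+y_k(-e)=\int\big(m_k(G_t)+m_k(G_{-t})\big)e^{ite}dt+o(1)=o(1),
\]
uniformly in $k$ and $e$. As $w_\delta$ is even, $\int w_\delta\,y_k\,de=o(1)$.

Integrate \eqref{eq:derivative} from $s_0$ to $s$. Only $O(\hbar^{1-d})$ indices $k$ contribute. If $e_k$ is at distance more than $\delta$ from both endpoints, its contribution is $o(1)$. Each remaining index contributes at most $2n(2\norm b_\infty)^{2n}$. This proves \eqref{eq:shift}.

\emph{Step 2: averaging.} Fix $\vartheta\in C_0^\infty(-2,2)$ with $0\leq\vartheta\leq1$ and $\vartheta=1$ on $[-1,1]$, and let $1\leq R\leq L$. By Lemmas~\ref{lem:HS} and~\ref{lem:words} and by \eqref{eq:window}, uniformly for $|s|\leq L$,
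\[
 \mathcal M(s)=(2\pi\hbar)^{d-1}\sum_k\vartheta\Big(\frac{e_k-s}R\Big)\int m_k(F_t)e^{it(e_k-s)}dt+O(R^{-1})+o(1),
\]
where $O(R^{-1})$ is uniform in $L$. We integrate against $w_L(s)\,ds$ and replace $w_L(s)$ by $w_L(e_k)$ in the $k$-th term. The replacement costs $O(R^2/L)$. We obtain
\[
 \int w_L(s)\mathcal M(s)\,ds=(2\pi\hbar)^{d-1}\sum_kw_L(e_k)m_k(c_R)+O(R^{-1}+R^2L^{-1})+o(1),
\]
with $c_R=\iint\vartheta(e/R)e^{ite}F_t\,dt\,de$. Proposition~\ref{prop:weyl} applies to $c_R$, and $c_R\to2\pi F_0$ uniformly as $R\to\infty$. Hence
\[
 \lim_{L\to\infty}\limsup_{\hbar\to0}\Big|\int w_L(s)\mathcal M(s)\,ds-J_\delta\Big|=0 .
\]
By \eqref{eq:window}, $\int w_L(s)N(s,\delta)\,ds\leq C\delta\hbar^{1-d}$. Averaging \eqref{eq:shift} therefore gives
\begin{equation}\label{eq:MJ}
 |\mathcal M(s_0)-J_\delta|\leq C_n\big(\delta+\hbar^{d-1}N(s_0,\delta)\big)+o(1).
\end{equation}

\emph{Step 3: removing the smoothing.} We have $\norm{[P_{s_0},B]-C_{s_0}}_1\leq2\norm b_\infty N(s_0,\delta)$. So \eqref{eq:MJ} remains true with $[P_{s_0},B]$ in place of $C_{s_0}$. For $z\in\Sigma$ we have $a^z=b^z$, and \eqref{eq:K} gives
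\[
 \norm{iK_{z,T}-\one_T\sC_z\one_T}_1\leq2\norm b_\infty\Tr\big(\one_T\one_{[-\delta,\delta]}(\sD)\one_T\big)\leq C\delta T .
\]
The kernel \eqref{eq:symmetric} decays rapidly off the diagonal. Hence $\Tr|\one_T\sC_z\one_T|^{2n}$ differs from $\int_0^TF_0(\Phi_tz)\,dt$ by an amount bounded in $z$ and $T$. Since $\mu$ is invariant,
\[
 \limsup_{T\to\infty}\Big|\frac1T\int_\Sigma\Tr|K_{z,T}|^{2n}d\mu-J_\delta\Big|\leq C_n\delta .
\]
As $\delta$ is arbitrary, $\Gamma_{2n}(a)$ exists, and $|\Gamma_{2n}(a)-J_\delta|\leq C_n\delta$.
\end{proof}

\begin{thm}\label{thm:f}
There is a measure $\nu$ on $(0,\infty)$ with bounded support and the following property. Let $f$ be continuous on $[0,\infty)$, with $f(\sigma)=O(\sigma^q)$ at $0$ for some $q>1/\kappa$. Then
\[
 \lim_{T\to\infty}\frac1T\int_\Sigma\Tr f(|K_{z,T}|)\,d\mu(z)=\int f\,d\nu .
\]
Moreover, for every $\eta>0$ there is $C_\eta$ such that for each $\delta\in(0,1]$,
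\[
 \Big|(2\pi\hbar)^{d-1}\Tr f(|[P,A]|)-\int f\,d\nu\Big|\leq\eta+C_\eta\big(\delta+\hbar^{d-1}N(0,\delta)\big)+o(1).
\]
\end{thm}

\begin{proof}
By Lemma~\ref{lem:sv}, all singular values lie in a fixed interval $[0,\sigma_0]$. By Lemma~\ref{lem:HS} and the Cauchy--Schwarz inequality, $\Tr|[P,A]|^{2n}=\Tr|[P,B]|^{2n}+o(\hbar^{1-d})$. So Proposition~\ref{prop:moments} gives the existence of the limit in $T$, and the estimate, when $f$ is an even polynomial vanishing at $0$.

For general $f$ choose $q'$ with $1/\kappa<q'<\min\{q,1\}$. By the Weierstrass theorem, for each $\eta>0$ there is such a polynomial $f_\eta$ with $|f(\sigma)-f_\eta(\sigma)|\leq\eta\sigma^{q'}$ on $[0,\sigma_0]$. By Lemma~\ref{lem:sv}, replacing $f$ by $f_\eta$ changes both normalised traces by at most $C\eta$. This gives the limit and the estimate for $f$.

The limit is a positive functional of $f$, so it is given by a measure $\nu$ when $f$ has compact support in $(0,\infty)$. Cutting off a general $f$ below $\sigma_1$ changes the limit by $O(\sigma_1^{q-q'})$, so the representation extends to $f$.
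\end{proof}

\subsection{The case with a cluster at the Fermi level}

We first locate clusters in phase space. Let $\hbar\to0$ along a sequence, let $\delta_\hbar\to0$, and put
\[
 \beta_\hbar=\hbar^{d-1}\sum_{|e_k|\leq\delta_\hbar}m_k .
\]
By Lemma~\ref{lem:packets} these measures have bounded mass, and their mass outside $U$ tends to zero. So a subsequence converges weakly, without loss of mass, to a measure $\beta$.

\begin{lemma}\label{lem:beta}
Every such $\beta$ is absolutely continuous with respect to $\mu$ and is concentrated on the periodic points of the flow.
\end{lemma}

\begin{proof}
Fix $M\geq1$ and $0<\eta<\varepsilon$. By Lemma~\ref{lem:packets}, $\beta_\hbar$ has mass at most $CM^{-2}$ outside $S_M(0)$, and density at most $C\hbar^{-1/2}r^{-1}$ on $S_M(0)$. We divide $S_M(0)$ according to the value of $V(x)$.

The part where $V\geq\eta$ is empty for small $\hbar$. The part where $0<|V|<\eta$ has mass at most $CM|\{0<|V|<\eta\}|$, by Lemma~\ref{lem:packets} c). Where $V\leq-\eta$, the density is at most $C_\eta\hbar^{-1/2}\one_{\{|p|\leq CM\sqrt\hbar\}}$. Polar coordinates in $\xi$ show that every weak limit of this part is bounded by a multiple of $\mu$.

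It remains to consider $V=0$. By Rademacher's theorem, almost every $x$ with $V(x)=0$ satisfies $\nabla V(x)=0$ and $V(x+y)=o(|y|^2)$. For such $x$, the condition $(x,\xi)\in S_M(0)$ forces $|\xi|\leq2M\sqrt\hbar$. With $\Pi=\one_{[-\delta_\hbar,\delta_\hbar]}(D)$, the mass of this part is therefore at most
\begin{equation}\label{eq:flat}
 C\hbar^{\frac d2-1}\int_{\{V=0\}}\int_{|\zeta|\leq2M}\norm{\Pi(e^{i\zeta\cdot y}\varphi)_{(x,0)}}^2\,d\zeta\,dx .
\end{equation}
For these $x$ and $v\in C_0^\infty(\R^d)$ we have $Dv_{(x,0)}=(-\Delta v)_{(x,0)}+o(1)$. Since $\norm{\Pi D}\to0$, we get $\Pi(\Delta v)_{(x,0)}\to0$. The functions $\Delta v$ are dense in $L^2(\R^d)$, so the integrand in \eqref{eq:flat} tends to zero. By dominated convergence, so does \eqref{eq:flat}.

Altogether, a $\mu$-null set has $\beta$-measure at most $CM^{-2}+CM|\{0<|V|<\eta\}|$. Letting $\eta\to0$ and then $M\to\infty$ proves absolute continuity.

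For the second claim, pass to a subsequence along which $\hbar^{d-1}\sum_k(1+e_k^2)^{-1}m_k$ converges to a finite measure $\beta'$. Choose $f(e)=\int\phi(t)e^{ite}dt\geq0$ with $f(0)=1$ and $\phi\in C_0^\infty(-1,1)$. For $T\geq2$ write $f(Te)=f_1(e)+f_2(e)$, where
\[
 f_1(e)=T^{-1}\int\vartheta(t)\phi(t/T)e^{ite}dt,\qquad|f_1(e)|\leq\frac C{T(1+e^2)},
\]
and $\vartheta$ is the cutoff used earlier. The Fourier integral of $f_2$ involves only times $1\leq|t|\leq T$.

The set $O_T=\{z\in U:\Phi_tz\neq z\text{ for }1\leq t\leq T\}$ is open. Let $c$ be real, smooth and supported in a small neighbourhood of a point of $O_T$, so that $c\,(c\circ\Phi_t)=0$ for $1\leq|t|\leq T$. By Lemma~\ref{lem:egorov}, $\Op(c)f_2(D)\Op(c)=o(1)$. Hence $\Op(c)(f_2\one_{[-R,R]})(D)\Op(c)$ has norm $O(R^{-2})+o(1)$ and rank $O(R\hbar^{1-d})$. Take its trace, bound the terms with $|e_k|>R$ by \eqref{eq:window}, and let $R\to\infty$. This gives $\sum_kf_2(e_k)m_k(c^2)=o(\hbar^{1-d})$. Consequently
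\[
 \int c^2d\beta\leq\limsup\hbar^{d-1}\sum_kf(Te_k)m_k(c^2)\leq\frac CT\int c^2d\beta',
\]
with $C$ independent of $c$ and $T$. A quadratic partition of unity yields $\beta(O_T)\leq C/T$. Every non-periodic point belongs to all the sets $O_T$, and the claim follows.
\end{proof}

\begin{prop}\label{prop:rare}
With $\hbar=1/\lambda$ in the integrand,
\begin{equation}\label{eq:rare}
 \lim_{\delta\to0}\limsup_{\Lambda\to\infty}\int_\Lambda^{\Lambda+1}\hbar^{d-1}N(0,\delta)\,d\lambda=0 .
\end{equation}
If the periodic points form a $\mu$-null set, then $\lim_{\delta\to0}\limsup_{\hbar\to0}\hbar^{d-1}N(0,\delta)=0$.
\end{prop}

\begin{proof}
If the second statement failed, there would be a non-zero limit measure $\beta$, contrary to Lemma~\ref{lem:beta}.

For the first, call an index $k$ with $|e_k|\leq\delta$ \emph{slow} if $\norm{Q\psi_k}^2\leq\sqrt\delta$, and \emph{fast} otherwise. We have
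\[
 \lim_{\delta\to0}\limsup_{\hbar\to0}\hbar^{d-1}\#\{\text{slow indices}\}=0 .
\]
Indeed, $m_k(|\xi|^2)=\norm{Q\psi_k}^2+\hbar\norm{\nabla\varphi}^2$, so otherwise some $\beta$ would charge the $\mu$-null set $\{\xi=0\}$.

The operators $H_{1/\lambda}$ form an analytic family of type (B) \cite[Chapter VII]{Kato}. Thus the $E_k$ are continuous and piecewise analytic in $\lambda$, and for almost every $\lambda$
\[
 \frac{dE_k}{d\lambda}=-\frac2\lambda\norm{Q\psi_k}^2\in[-C\lambda^{-1},0].
\]
If $|e_k|\leq1$ somewhere in $[\Lambda,\Lambda+1]$, then $|e_k|\leq C$ at $\lambda=\Lambda$. By \eqref{eq:window} there are at most $C\Lambda^{d-1}$ such indices. While $k$ is fast, the monotone function $E_k$ lies in $[-\delta/\Lambda,\delta/\Lambda]$ and decreases with speed at least $2\sqrt\delta/(\Lambda+1)$. So $k$ is fast on a subset of $[\Lambda,\Lambda+1]$ of measure at most $2\sqrt\delta$. The fast indices therefore contribute at most $C\sqrt\delta$ to the integral.
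\end{proof}

We now prove a lower bound that also holds when the Fermi level cuts through a cluster.

\begin{thm}\label{thm:lower}
For every $\tau>0$,
\[
 \liminf_{\hbar\to0}\,(2\pi\hbar)^{d-1}\Tr\log\big(1+\tau^2|[P,A]|^2\big)\geq\int\log(1+\tau^2\sigma^2)\,d\nu(\sigma).
\]
\end{thm}

\begin{proof}
Replacing $A$ by $\tau A$, we may take $\tau=1$. For $Z$ of finite rank let $\ell(Z)=\log\det(1+Z^*Z)$. For non-negative operators of finite rank,
\begin{equation}\label{eq:lip}
 |\log\det(1+W)-\log\det(1+W')|\leq\norm{W-W'}_1 .
\end{equation}
By this and Lemma~\ref{lem:HS}, it is enough to bound $\ell([P,B])$ from below.

\emph{Step 1: isolating the cluster.} We work along a sequence $\hbar\to0$ that realises the lower limit. By Helly's theorem we may assume that $\hbar^{d-1}N(0,s)\to n(s)$ for all $s>0$, with $n$ non-decreasing. Let $s>0$ be a continuity point of $n$. Then $\limsup\hbar^{d-1}N(s,\delta)\to0$ as $\delta\to0$, so by Proposition~\ref{prop:moments} all even moments of $[P_s,B]$ converge. Approximating $\sigma^{-2}\log(1+\sigma^2)$ by even polynomials, we get
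\begin{equation}\label{eq:good}
 (2\pi\hbar)^{d-1}\ell([P_s,B])\longrightarrow\int\log(1+\sigma^2)\,d\nu .
\end{equation}
By a diagonal argument there are positive $s_\hbar\to0$ such that \eqref{eq:good} holds with $s=s_\hbar$, and $\hbar^{d-1}N(0,s_\hbar)\to n(0+)$. Put
\[
 \Pi_-=\one_{(-\infty,-s_\hbar)}(D),\qquad\Pi=\one_{[-s_\hbar,s_\hbar]}(D),\qquad\Pi_+=\one_{(s_\hbar,\infty)}(D).
\]
We have $\ell([P_s,B])=\ell(P_s^\perp BP_s)+\ell(P_s^\perp B^*P_s)$ for $s=0$ and $s=s_\hbar$. So it suffices to prove
\begin{equation}\label{eq:goal}
 \ell(P^\perp BP)\geq\ell\big(\Pi_+B(\Pi_-+\Pi)\big)-o(\hbar^{1-d}),
\end{equation}
since the same proof applies to $B^*$.

\emph{Step 2: a determinant inequality.} Let $X=\Pi_+B\Pi_-$ and
\[
 W_+=\Pi B^*\Pi_+(1+XX^*)^{-1}\Pi_+B\Pi,\qquad W_-=\Pi B\Pi_-(1+X^*X)^{-1}\Pi_-B^*\Pi .
\]
Let $\Pi=\Pi_1+\Pi_2$ be an orthogonal decomposition, and $Z=(\Pi_++\Pi_2)B(\Pi_-+\Pi_1)$. Then $\det(1+Z^*Z)=\det(1+Z-Z^*)$. The compression of $1+Z-Z^*$ to the range of $\Pi^\perp$ is $1+X-X^*$. Its Schur complement, written with respect to $\Pi_1$ and $\Pi_2$, is
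\[
 \begin{pmatrix}S_1&-Y^*\\Y&S_2\end{pmatrix},\qquad S_1=1+\Pi_1W_+\Pi_1,\quad S_2=1+\Pi_2W_-\Pi_2,
\]
where $Y=\Pi_2(B-BX^*(1+XX^*)^{-1}B)\Pi_1$. This matrix has determinant $\det S_1\det(S_2+YS_1^{-1}Y^*)\geq\det S_1\det S_2$. We take first $\Pi_1=\Pi P$, and then $\Pi_1=\Pi$, in which case equality holds. The results are
\begin{align*}
 \ell(P^\perp BP)&\geq\ell(X)+\log\det(1+PW_+P)+\log\det(1+P^\perp W_-P^\perp),\\
 \ell\big(\Pi_+B(\Pi_-+\Pi)\big)&=\ell(X)+\log\det(1+W_+).
\end{align*}
Fischer's inequality for positive block matrices gives $\det(1+W_+)\leq\det(1+PW_+P)\det(1+P^\perp W_+P^\perp)$. In view of \eqref{eq:lip}, the bound \eqref{eq:goal} will follow from
\begin{equation}\label{eq:W}
 \norm{W_+-W_-}_1=o(\hbar^{1-d}).
\end{equation}

\emph{Step 3: proof of \eqref{eq:W}.} The rank of $\Pi$ is $O(\hbar^{1-d})$, and the inverses in $W_\pm$ can be approximated in norm by polynomials. So it is enough to prove \eqref{eq:W}, for each $j\geq0$, with $W_+$ and $W_-$ replaced by
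\begin{equation}\label{eq:twowords}
 \Pi B^*\Pi_+(B\Pi_-B^*\Pi_+)^jB\Pi\qquad\text{and}\qquad\Pi B\Pi_-(B^*\Pi_+B\Pi_-)^jB^*\Pi .
\end{equation}
Let $0<\eta<1$ and $R\geq2$, and choose $f\in C_0^\infty(0,\infty)$ with $0\leq f\leq1$ and $f=1$ on $[\eta,R]$. We replace the factors $\Pi_\pm$ by $f(\pm D)$, one at a time.

For small $\hbar$, the difference $\Pi_\pm-f(\pm D)$ has two parts. One has rank at most $N(0,\eta)-N(0,s_\hbar)$. The other lives in $\{\pm D>R\}$, and it is followed by $B$ or $B^*$ and then by a function of $D$ supported in $\{\pm D\leq1\}$. By \eqref{eq:sylvester} with $n=1$, this product has norm $O(R^{-1})$. So the replacements change \eqref{eq:twowords} in trace norm by at most
\begin{equation}\label{eq:cost}
 C_j\hbar^{1-d}\big(n(\eta)-n(0+)+R^{-1}+o(1)\big).
\end{equation}

Write $f(\pm D)=\int\phi_\pm(t)e^{itD}dt$. Since $f$ is real, $\phi_-=\overline{\phi_+}$. In the two modified products we move all exponentials to the right by Lemma~\ref{lem:egorov}, and use $e^{itD}\Pi=\Pi+o(1)$. The first product becomes $\Pi\Op(c)\Pi+o(1)$ for some $c\in\mathcal C$. The second is obtained from the first by exchanging $b$ with $\bar b$ and $\phi_+$ with $\phi_-$, so it becomes $\Pi\Op(\bar c)\Pi+o(1)$. But the first product is self-adjoint. Hence the two differ by $o(1)$ in norm, and by $o(\hbar^{1-d})$ in trace norm. Letting $\eta\to0$ and $R\to\infty$ in \eqref{eq:cost} proves \eqref{eq:W}.
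\end{proof}

\section{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:sv} and the remarks after \eqref{eq:agmon} show that $\gamma_q$ is bounded on $(0,\hbar_0]$. Theorem~\ref{thm:f} with $f(\sigma)=\sigma^q$ shows that $\Gamma_q(a)=\int\sigma^qd\nu$ exists and is finite, and that
\begin{equation}\label{eq:final}
 |\gamma_q(\hbar)-\Gamma_q(a)|\leq\eta+C_\eta\big(\delta+\hbar^{d-1}N(0,\delta)\big)+o(1).
\end{equation}
Computing $\norm{K_{z,T}}_2^2$ from the kernel and using the invariance of $\mu$, we find
\begin{equation}\label{eq:Gamma2}
 \Gamma_2(a)=\frac1{4\pi^2}\int_\Sigma\int_\R\frac{|a(\Phi_tz)-a(z)|^2}{t^2}\,dt\,d\mu(z).
\end{equation}
So $\nu=0$ exactly when $\{p,a\}=0$ $\mu$-almost everywhere. This proves the statement on positivity.

Part iii) follows from \eqref{eq:final} and the second statement of Proposition~\ref{prop:rare}, by letting $\hbar$, $\delta$ and $\eta$ tend to zero in this order. In the same way \eqref{eq:rare} gives
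\[
 \epsilon_n:=\int_n^{n+1}|\gamma_q(1/\lambda)-\Gamma_q(a)|\,d\lambda\longrightarrow0\qquad(n\to\infty).
\]
Let $\mathcal E\cap[n,n+1)$ be the set where the integrand exceeds $\sqrt{\epsilon_n}$. Its measure is at most $\sqrt{\epsilon_n}$, and i) follows.

By i), $\liminf\gamma_q\leq\Gamma_q(a)$. For $0<q<2$ there is $c_q>0$ such that
\[
 \sigma^q=c_q\int_0^\infty\log(1+\tau^2\sigma^2)\,\tau^{-1-q}\,d\tau .
\]
Theorem~\ref{thm:lower} and Fatou's lemma thus give $\liminf\gamma_q\geq\int\sigma^qd\nu$. For $q=2$ we use $\sigma^2\geq\tau^{-2}\log(1+\tau^2\sigma^2)$ and let $\tau\to0$. This proves ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Apply Theorem~\ref{thm:main} with $A=u$ and $q=2$, and use \eqref{eq:Gamma2}. The bracket $\{p,u\}=2\xi\cdot\nabla u$ vanishes $\mu$-almost everywhere only if $\nabla u=0$ on $\{V<0\}$.
\end{proof}

\appendix
\section{A resonant double well}

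\begin{proof}[Proof of Proposition~\ref{prop:example}]
Let
\[
 V(x)=(|x_1|-2)^2+x_2^2+\dots+x_d^2-1 .
\]
Assumption~\ref{ass} holds with $\varepsilon=1$, $\Omega_\varepsilon=\{V<1\}$ and $\Omega_V=\{V<2\}$, and $V$ is smooth in $\Omega_V$. We consider $\tilde x=(x_1+x_2)/\sqrt2$ and $\tilde Q=(Q_1+Q_2)/\sqrt2$, which become $x_1$ and $Q_1$ after a rotation of the coordinates. For these operators $\norm{[P,A]}_q^q=2\norm{P^\perp AP}_q^q$.

Let $h_\alpha$ be the Hermite functions of the well centred at $(2,0,\dots,0)$, and let $J$ be the reflection in $x_1=0$. We separate variables. The even and odd states in $x_1$ are the Neumann and Dirichlet eigenfunctions of $-\hbar^2\partial^2+(x_1-2)^2$ on $(0,\infty)$. At energies below $3$ they are exponentially small near $0$, as are the eigenfunctions on the whole line, whose eigenvalues are $2\hbar$ apart. So the eigenfunctions and eigenvalues of $H_\hbar$ below $1$ are
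\[
 \psi_\alpha^\pm=2^{-\frac12}(h_\alpha\pm Jh_\alpha)+O(\hbar^\infty),\qquad E_\alpha^\pm=\hbar(2|\alpha|+d)-1+O(\hbar^\infty).
\]
Moreover,
\begin{equation}\label{eq:split}
 E_\alpha^+<\hbar(2|\alpha|+d)-1<E_\alpha^- .
\end{equation}
To see this, let $v$ be the one-dimensional Hermite function of index $\alpha_1$ centred at $2$. The half-line $(-\infty,0]$ is classically forbidden, so all $\alpha_1$ zeros of $v$ are positive and $v'(0)/v(0)>0$. Thus $v$ is the eigenfunction of index $\alpha_1$ of a Robin problem on $(0,\infty)$ with positive parameter. Its eigenvalue lies strictly between the Neumann and Dirichlet eigenvalues of the same index, which is \eqref{eq:split}.

Errors $O(\hbar^\infty)$ do not affect what follows, and we omit them. Let $d_n$ be the number of $\alpha$ with $|\alpha|=n$. Let $\mathbb E$ denote the average over the simplex $\{\tau\in[0,1]^d:\sum_j\tau_j=1\}$. We compare two sequences of values of $\hbar$. Along both, $\hbar^{d-1}d_n$ tends to the same positive limit.

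First let $\hbar=(2n+d+1)^{-1}$. Then $P$ projects onto the $h_\alpha$ and $Jh_\alpha$ with $|\alpha|\leq n$. Each well is rotation invariant. So for $A=\tilde x$ and for $A=\tilde Q$, the ladder operators show that the non-zero singular values of $P^\perp AP$ are $(\hbar(\alpha_1+1)/2)^{1/2}$, $|\alpha|=n$, each taken twice. Therefore
\begin{equation}\label{eq:regular}
 d_n^{-1}\norm{P^\perp AP}_q^q\longrightarrow2^{1-q}\,\mathbb E\,\tau_1^{q/2}.
\end{equation}
Here $N(0,\frac12)=0$ for large $n$. By \eqref{eq:final}, $\gamma_q\to\Gamma_q(a)$ along this sequence.

Now let $\hbar=(2n+d)^{-1}$. By \eqref{eq:split}, the range of $P$ is spanned by all states with $|\alpha|<n$ and the even states with $|\alpha|=n$. Since $\scp{\psi_\alpha^-}{\tilde x\psi_\alpha^+}=\sqrt2$, we get $\norm{P^\perp\tilde xP}_q^q\geq2^{q/2}d_n$ for $q\geq1$. The number $2^{q/2}$ exceeds the limit in \eqref{eq:regular}, which proves the claim for the position.

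The operator $\tilde Q$ changes $|\alpha|$ by one. With $\mathrm e_j$ the unit multi-indices, its raising part is
\[
 \psi_\alpha^\pm\longmapsto\tfrac i2\sqrt\hbar\,\big(\sqrt{\alpha_1+1}\,\psi^\mp_{\alpha+\mathrm e_1}+\sqrt{\alpha_2+1}\,\psi^\pm_{\alpha+\mathrm e_2}\big).
\]
So $P^\perp\tilde QP$ is the direct sum of two maps. The first, $Z_1$, goes from the even states of level $n$ to level $n+1$. The second, $Z_2$, goes from level $n-1$ to the odd states of level $n$. The two terms above have opposite parity. Hence $Z_1^*Z_1$ and $Z_2Z_2^*$ are diagonal, with entries $\frac\hbar4(\alpha_1+\alpha_2+2)$ and $\frac\hbar4(\alpha_1+\alpha_2)$, $|\alpha|=n$. It follows that
\[
 d_n^{-1}\norm{P^\perp\tilde QP}_q^q\longrightarrow2^{1-q}\,\mathbb E\Big(\frac{\tau_1+\tau_2}2\Big)^{q/2}.
\]
The function $t^{q/2}$ is strictly concave for $q<2$ and strictly convex for $q>2$. So this limit is larger than the one in \eqref{eq:regular} for $q<2$, and smaller for $q>2$.
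\end{proof}

\end{document}
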